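\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\Hub}{H^{\mathrm{Hub}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vac}{\mathrm{vac}}

\begin{document}
\title[The Hubbard Model from 3D Many-Body Dynamics]{On the Rigorous Derivation
of the Hubbard Model from 3D Quantum Many-Body Dynamics}
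\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin-$\frac12$ fermions in a deep optical lattice with a repulsive
short-range interaction, hard spheres included. On the time scale of tunneling,
the band gap and the interaction both enter the BBGKY hierarchy with diverging
coefficients. We show that a bound on the energy per site forces a structure on
the marginal densities which cancels these divergences. The spatially averaged
correlation functions then follow the Hubbard dynamics, with the coupling
constant given by the scattering length. The error is smaller than any power of
the inverse lattice depth, uniformly in the volume and the number of particles.
We also prove that the pressure and the ground state energy converge, and that
all limits of Gibbs states are equilibrium states of the Hubbard model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

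The Hubbard Hamiltonian \cite{Hubbard} on a cubic lattice $\Lambda$,
\begin{equation}\label{E:Hub}
\Hub=\sum_{n\in\Lambda}\sum_{\sigma=\uparrow,\downarrow}\sum_{i=1}^3
J_i\,(c_{n+\be_i,\sigma}-c_{n\sigma})^*(c_{n+\be_i,\sigma}-c_{n\sigma})
+U\sum_{n\in\Lambda}c_{n\uparrow}^*c_{n\uparrow}c_{n\downarrow}^*c_{n\downarrow},
\end{equation}
is commonly accepted as the description of interacting fermions in a deep
periodic potential. Cold atoms are used as quantum simulators of \eqref{E:Hub}
on this premise. The proposal goes back to \cite{Jaksch,Hofstetter}, and the
experiments have since observed the Mott insulator \cite{Jordens}, transport
far from equilibrium \cite{Schneider} and antiferromagnetic correlations
\cite{Mazurenko}. (See \cite{Esslinger} for a review.)

The atoms themselves move in the continuum. Let $L\geq10$ be an integer,
$\mathbb{T}=(\mathbb{R}/L\mathbb{Z})^3$ and $\Lambda=(\mathbb{Z}/L\mathbb{Z})^3$.
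On the fermionic Fock space over $L^2(\mathbb{T}\times\{\uparrow,\downarrow\})$,
their Hamiltonian is
\begin{equation}\label{E:H}
H=\sum_{j}\big(-\triangle_{x_j}+W(x_j)\big)+\sum_{i<j}V(x_i-x_j),\qquad
W(x)=\sum_{i=1}^3\lambda_i^2\sin^2(\pi x^i),
\end{equation}
where $V\geq0$ has short range. An experiment has two stages, and each of them
raises a mathematical question.

\medskip
\noindent\textbf{Step A}. Load the atoms into the lattice and cool them until
the temperature is comparable to the tunneling energy.

\begin{problem}\label{P:A}
Show that, for large $\lambda_i$, the Gibbs states and ground states of
\eqref{E:H} are described by those of \eqref{E:Hub}.
\end{problem}

\noindent\textbf{Step B}. Prepare a state of low energy out of equilibrium and
let it evolve for many tunneling times.

\begin{problem}\label{P:B}
Show that, for large $\lambda_i$, the evolution generated by \eqref{E:H} is
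described by the one generated by \eqref{E:Hub}.
\end{problem}

The number of atoms in these experiments is far larger than the lattice depth,
and the questions asked of the Hubbard model concern the thermodynamic limit. It
is therefore not enough to send $\lambda_i\to\infty$ with the system size fixed.
In this paper we solve both problems with no relation between the depth, the
volume and the particle number.

We first identify the parameters. Let $u_i>0$ be the $1$-periodic ground state
of $-\partial^2+\lambda_i^2\sin^2(\pi x)$, with eigenvalue $\fe_i$ and
$\int_0^1u_i^2=1$. Put $u(x)=\prod_iu_i(x^i)$, $\fe=\sum_i\fe_i$ and
$Q_n=n+[-\frac12,\frac12)^3$. The functions $u\one_{Q_n}$, $n\in\Lambda$, are
orthonormal. From now on $c_{n\sigma}$ is the annihilation operator of the
orbital $u\one_{Q_n}$ with spin $\sigma$, so that \eqref{E:Hub} acts on the
continuum Fock space. Let $\fa$ be the scattering length of $V$, and define
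\begin{equation}\label{E:param}
t_i=\Big(\int_0^1u_i^{-2}\Big)^{-1},\qquad t=\max_it_i,\qquad
J_i=\frac{t_i}{t},\qquad U=\frac{8\pi\fa}{t}\int_{Q_0}u^4\,dx .
\end{equation}
The number $t_i$ is exponentially small in $\lambda_i$ and is asymptotically a
quarter of the width of the lowest band (Lemma \ref{L:1D}). The formula for $U$
is the one predicted in \cite{Jaksch}. With $\cN$ the number operator, we
subtract the zero-point energy and measure energy in units of $t$:
\begin{equation}\label{E:K}
K=t^{-1}(H-\fe\cN)\geq0 .
\end{equation}
We define $K$ by its quadratic form. The form domain is denoted by $\cH^1$, and
$K$ is self-adjoint on the closure $\cH$ of $\cH^1$ in Fock space. If $V$ has a
hard core, $\cH$ is a proper subspace.

Fix $\eta,U_0>0$. The depths $\lambda_i$ and the potential $V$ may depend on a
large parameter $\lambda$ in any way compatible with the following assumptions:

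\smallskip
(a) $\lambda\leq\lambda_i\leq10\lambda$ for $i=1,2,3$;

(b) $V:\mathbb{R}^3\to[0,\infty]$ is measurable and radial, and $V(x)=0$ for
$|x|>t^\eta$;

(c) $U\leq U_0$.
\smallskip

A \emph{monomial of degree $m$} is a product of $m$ operators $c_{n\sigma}$ or
$c_{n\sigma}^*$. We write $A_n$ for the translate of a monomial $A$ by
$n\in\Lambda$. Our answer to Problem \ref{P:B} is the following.

\begin{theorem}[main theorem, dynamics]\label{T:dyn}
Assume \textnormal{(a)--(c)}, and let $E,T>0$ and $m\in\mathbb{N}$. There are
$\kappa,\lambda_0>0$, depending only on $\eta,U_0,E,T,m$, with the following
property. Let $\lambda\geq\lambda_0$ and $L\geq10$, and let $\rho$ be a density
matrix on $\cH$ with
\begin{equation}\label{E:energy}
\tr\rho K\leq EL^3 .
\end{equation}
Then every monomial $A$ of degree at most $m$ satisfies
\begin{equation*}
\sup_{|s|\leq T}\frac1{L^3}\sum_{n\in\Lambda}
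\Big|\tr\big(e^{-isK}\rho\,e^{isK}-e^{-is\Hub}\rho\,e^{is\Hub}\big)A_n\Big|
\leq\exp\Big(-\frac{\kappa\lambda}{\log\lambda}\Big),
\end{equation*}
where $\Hub$ has the parameters \eqref{E:param}.
\end{theorem}

For Problem \ref{P:A}, let $\beta\in(0,\infty)$ and $\mu\in\mathbb{R}$, and put
\begin{equation*}
Z(\beta,\mu)=\tr_{\cH}e^{-\beta(K-\mu\cN)},\qquad
\rho_{\beta,\mu}=\frac{e^{-\beta(K-\mu\cN)}}{Z(\beta,\mu)},\qquad
p_{\lambda,L}(\beta,\mu)=\frac{\log Z(\beta,\mu)}{\beta L^3}.
\end{equation*}
For $\beta=\infty$, let $\rho_{\infty,\mu}$ be the normalized projection onto
the ground states of $K-\mu\cN$, and let
$p_{\lambda,L}(\infty,\mu)=-L^{-3}\inf\operatorname{spec}(K-\mu\cN)$.

\begin{theorem}[main theorem, equilibrium]\label{T:eq}
Assume \textnormal{(a)--(c)}. Let $\lambda\to\infty$ and $L\to\infty$ at
arbitrary relative speed, and suppose that $J_1,J_2,J_3$ and $U$ converge.
Consider the Hubbard model on $\mathbb{Z}^3$ with the limiting parameters. Then,
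for all $\beta\in(0,\infty]$ and $\mu\in\mathbb{R}$:

\textnormal{(i)} every weak* limit point of the states
$A\mapsto\tr\rho_{\beta,\mu}A$ on the algebra of the $c_{n\sigma}$ is a
translation invariant KMS state of that model at $(\beta,\mu)$, or a ground state
if $\beta=\infty$;

\textnormal{(ii)} $p_{\lambda,L}(\beta,\mu)$ converges to its pressure
$p^{\mathrm{Hub}}(\beta,\mu)$.
\end{theorem}

We make some remarks on the hypotheses. Assumption (c) gives $\fa\leq U_0t$, so
hard spheres of diameter $\fa$ satisfy (b) with any $\eta<1$. So does
$V=\fa^{-2}V_1(\cdot/\fa)$ for any radial, compactly supported $V_1\geq0$ of
scattering length one. The choice $\lambda_1=\lambda_2=\lambda$,
$\lambda_3=10\lambda$ gives $J_3\leq e^{-\lambda}$ and produces decoupled layers
of the 2D Hubbard model. The sites of $A$ may be arbitrarily far apart, and the
average over $n$ is superfluous when $\rho$ is translation invariant. Finally,
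\eqref{E:energy} is the only condition on the initial datum, and it does not
restrict which lattice states can be reached.

\begin{proposition}\label{P:data}
Assume \textnormal{(a)--(c)}. For each $\lambda$, choose $L\geq10$ and an even
state $\omega$ on the algebra of the $c_{n\sigma}$, $n\in\Lambda$. Then for
large $\lambda$ there are density matrices $\rho$ on $\cH$ which satisfy
\eqref{E:energy} with $E=25+U_0$, such that
$L^{-3}\sum_n|\tr\rho A_n-\omega(A_n)|\to0$ for every fixed monomial $A$.
\end{proposition}

We now discuss earlier work. For a single particle, the tight-binding limit was
analyzed by Harrell \cite{Harrell} and Simon \cite{Simon}, and in more general
geometries by Fefferman, Lee-Thorp and Weinstein \cite{FLW} and by Shapiro and
Weinstein \cite{SW}. Discrete nonlinear Schr\"odinger equations were derived
from continuous ones in \cite{BS,PS}. At the many-body level, Rougerie and
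Spehner \cite{RS} and Olgiati, Rougerie and Spehner \cite{ORS} compared the
ground state of mean-field bosons in a double well with the two-site
Bose--Hubbard model. The closest result in which the limit is again a strongly
correlated quantum system is that of Seiringer and Yin \cite{SY}. They obtained
the eigenvalues and eigenfunctions of the Lieb--Liniger model from a 3D gas with
a general repulsive interaction, with errors that grow with the particle number.
(The ground state energy had been treated in \cite{LSY}.) We know of no earlier
derivation of the Hubbard model from \eqref{E:H} which is uniform in the volume,
either for the dynamics or in equilibrium.

Our strategy comes from the derivation by Chen and Holmer \cite{CH} of the 2D
cubic NLS from strongly confined 3D bosons, a result later extended by
Bo\ss mann \cite{Bossmann}. In \cite{CH} the confinement puts a diverging
coefficient into the BBGKY hierarchy. Chen and Holmer subtract the zero-point
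energy and use the conserved remainder to force the marginal densities into the
ground state of the fast variable. They then identify the limiting hierarchy and
invoke its uniqueness. In our problem the marginal densities, with the
grand canonical normalization, formally satisfy
\begin{equation}\label{E:BBGKY}
\begin{aligned}
i\partial_s\gamma^{(k)}={}&\frac1t\sum_{j=1}^k\big[-\triangle_{x_j}+W(x_j),\gamma^{(k)}\big]
+\frac1t\sum_{i<j}^k\big[V(x_i-x_j),\gamma^{(k)}\big]\\
&+\frac1t\sum_{j=1}^k\tr_{k+1}\big[V(x_j-x_{k+1}),\gamma^{(k+1)}\big],
\end{aligned}
\end{equation}
and the fast variable is the position inside a cell.

There are three obstacles which are absent from \cite{CH}. First, every term of
\eqref{E:BBGKY} is of the form $\infty-\infty$, and the hopping is an
exponentially small residue of the first one. Second, the wave function cannot
be projected onto the lowest band. Condition \eqref{E:energy} allows a number of
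excited particles proportional to $tL^3$, which is unbounded, and for hard
spheres a projected state has infinite energy. Nor can we localize the dynamics
by a Lieb--Robinson bound: the excited particles are fast, and continuum bounds
such as \cite{GNRS} require a smeared interaction. Third, the energy estimate of
\cite{CH} uses all powers of the Hamiltonian, while we control only the mean
energy per site.

We deal with these by leaving the state alone and modifying the annihilation
operators. The modified operators respect the hard cores, and their commutator
with $K$ can be computed up to an error controlled by the \emph{local} energy.
Several ingredients of this construction are borrowed. The correlation factor is
of Jastrow--Dyson type \cite{Dyson}. Testing against the scattering solution, and
trading $V$ for a softer potential, appear in the work of Erd\H{o}s, Schlein and
Yau \cite{ESY} and of Pickl \cite{Pickl}, and are akin to the oscillating test
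functions of Cioranescu and Murat \cite{CM}. The description of tunneling by
capacities and equilibrium potentials is standard in the theory of metastability
\cite{BGK}.

\section{Outline of the proof of Theorems \ref{T:dyn} and \ref{T:eq}}

We fix notation first. Throughout, $\lambda$ is large, and $\eta\leq\frac1{12}$,
which is no loss of generality. We write $X\lesssim Y$ if $X\leq\lambda^CY$ with
$C$ depending only on $\eta$ and $U_0$, and we use $O(\cdot)$ in the same sense
in Sections \ref{S:energy}--\ref{S:hier}. Since $t\leq e^{-\lambda/5}$ by Lemma
\ref{L:1D}, these factors are beaten by any positive power of $t$. We have
$\fa\lesssim t$, because $\int_{Q_0}u^4\geq1$. Set
\begin{equation}\label{E:scales}
\ell=4t^\eta,\qquad\eps=\ell^{1/4},\qquad\text{so that}\qquad t\leq\ell^{12}.
\end{equation}

We divide each $N$-particle wave function by $\prod_ju(x_j)$. The one-particle
space becomes $L^2(dz)$, where $z=(x,\sigma)$, and $dz$ stands for the sum over
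$\sigma$ and the measure $d\fm(x)=u(x)^2dx$. Each cell has $\fm(Q_n)=1$.
Integrals $dX$ and $dY$ over configurations use the product measure and include
the sum over the particle number. The form of $K$ becomes
\begin{equation*}
\cE(\Phi,\Psi)=\frac1t\int\Big(\sum_j\nabla_j\overline\Phi\cdot\nabla_j\Psi
+\sum_{i<j}V(x_i-x_j)\overline\Phi\Psi\Big)dX .
\end{equation*}
For an $N$-particle configuration $Y$, let
$(a_z\Psi)(Y)=\sqrt{N+1}\,\Psi(z,Y)$. Then
$c_{n\sigma}=\int_{Q_n}a_{x,\sigma}\,d\fm(x)$. We put
$\mathsf{n}(n)=\sum_\sigma c_{n\sigma}^*c_{n\sigma}$, and $d\Gamma$ denotes
second quantization.

For $D\subset\Lambda$, let $\Omega_D=\bigcup_{n\in D}Q_n$, and define the local
energy and the local energy norm by
\begin{gather*}
\cE_D(\Psi)=\frac1t\int_{\Omega_D}dz\Big(\|\nabla_xa_z\Psi\|^2
+\frac12\int dz'\,V(x-x')\|a_{z'}a_z\Psi\|^2\Big),\\
\|\Psi\|_D^2=\|\Psi\|^2+\cE_D(\Psi).
\end{gather*}
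The local energy is nonnegative and additive in $D$. In particular
\begin{equation}\label{E:sum}
\sum_{n\in\Lambda}\cE_{D+n}(\Psi)=|D|\,\cE(\Psi,\Psi).
\end{equation}

Most estimates take place near the origin. There we use
\begin{equation*}
S=[-1,1]^3,\qquad S'=[-2,2]^3,\qquad D_0=\{-3,\dots,3\}^3,
\end{equation*}
and we abbreviate the subscript $D_0$ to $0$. Let $\nu(Y)$ be the number of
particles of $Y$ in $S'$. Appendix \ref{A:basic} provides four functions:
\begin{itemize}
\item $\theta$, an approximation of $\one_{Q_0}$ with $0\leq\theta\leq\one_S$;
\item $\Theta$, a cutoff with $\one_{S'}\leq\Theta\leq\one_{\Omega_0}$;
\item $f$, the scattering solution of $V$, modified so that $f=1$ for
$|x|\geq\ell$;
\item $v$, a bounded potential with $-2\triangle f+Vf=v$ and $\int v=8\pi\fa$.
\end{itemize}
With these we form
\begin{equation*}
F(x,Y)=\prod_jf(x-y_j),\qquad G(Y)=\prod_jg(y_j),\qquad g=e^{-\eps\Theta}.
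\end{equation*}
Note that $G\leq e^{-\eps\nu}$.

The proof has five steps.

\medskip
\noindent\textbf{Step I} (Energy estimate). Theorem \ref{T:energy} bounds the
number of particles outside the orbitals $u\one_{Q_n}$ by $t$ times the local
energy. The Pauli principle then controls the local particle number.

\medskip
\noindent\textbf{Step II} (Dressed operators). We replace $c_{0\sigma}$ by
\begin{equation}\label{E:b}
(b_{0\sigma}\Psi)(Y)=G(Y)\int\theta(x)F(x,Y)\,(a_{x,\sigma}\Psi)(Y)\,d\fm(x),
\end{equation}
and define $b_{n\sigma}$ by translation. The factor $\theta$ will produce the
hopping and $F$ the scattering length, while $G$ suppresses crowded
configurations. Theorem \ref{T:dress} shows that $b_{n\sigma}$ is close to
$c_{n\sigma}$ and acts boundedly for the local energy norms.

\medskip
\noindent\textbf{Step III} (The Hubbard hierarchy). Theorem \ref{T:comm} shows
that $[K,b_{n\sigma}]$ equals $[\Hub,c_{n\sigma}]$ up to an exponentially small
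multiple of the local energy. By \eqref{E:sum} and energy conservation, the
correlation functions solve the Hubbard hierarchy up to a small averaged error.

\medskip
\noindent\textbf{Step IV} (Uniqueness). A quantitative uniqueness argument for
that hierarchy gives Theorem \ref{T:dyn}.

\medskip
\noindent\textbf{Step V} (Equilibrium). Step III also lets us pass to the limit
in the energy-entropy balance inequalities. This gives Theorem \ref{T:eq}.

\section{Energy estimate}\label{S:energy}

Let $P_D$ be the one-particle projection onto the span of the orbitals
$\one_{Q_n}$, $n\in D$, with both spins. Put $\cN_D=d\Gamma(\one_{\Omega_D})$ and
$\cN_D^+=d\Gamma(\one_{\Omega_D}-P_D)$. These two operators commute and have
integer spectrum. We write $\la B\ra_\Psi=\la\Psi,B\Psi\ra$.

\begin{theorem}\label{T:energy}
For all $D\subset\Lambda$ and $\Psi\in\cH^1$,
\begin{equation}\label{E:en}
\la\cN_D^+\ra_\Psi\leq t\,\cE_D(\Psi),\qquad\cN_D\leq2|D|+\cN_D^+ .
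\end{equation}
\end{theorem}

\begin{proof}
We have
\begin{equation*}
\la\cN_D^+\ra_\Psi=\sum_{n\in D}\sum_\sigma\int_{Q_n}
\|a_{x,\sigma}\Psi-c_{n\sigma}\Psi\|^2\,d\fm(x),
\end{equation*}
so the first inequality is the Poincar\'e inequality \eqref{E:poin}. The second
holds because $P_D$ has rank $2|D|$ and the particles are fermions.
\end{proof}

Let $\Pi(X)$ be the number of ordered pairs of distinct particles of $X$ which
lie in $S'$ at distance at most $2\ell$. Let
\begin{equation*}
R_\Psi(Y)^2=\sum_\sigma\big\|u(x)\,(a_{x,\sigma}\Psi)(Y)\big\|_{L^6(S',dx)}^2 .
\end{equation*}

\begin{corollary}\label{C:energy}
For $\Psi\in\cH^1$,
\begin{gather}
\la\cN_0\ra_\Psi^{1/2}+\|(1+\nu)e^{-\eps\nu}\Psi\|\lesssim\|\Psi\|_0,\qquad
\|(1-G)\Psi\|\lesssim\eps^{1/2}\|\Psi\|_0,\label{E:c1}\\
\int|\nabla\Theta(x)|^2\|a_z\Psi\|^2dz\lesssim t\|\Psi\|_0^2,\qquad
\|G\Psi\|_0\lesssim\|\Psi\|_0,\label{E:c2}\\
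\|R_\Psi\|_{L^2(dY)}\lesssim\|\Psi\|_0,\qquad
\big\la(1+\nu)e^{-2\eps\nu}\,\Pi\big\ra_\Psi\lesssim\eps^{-2}\ell^2\|\Psi\|_0^2 .
\label{E:c3}
\end{gather}
\end{corollary}

\begin{proof}
The bound on $\la\cN_0\ra_\Psi$ is immediate from \eqref{E:en}. The same
inequalities give $\one(\cN_0>2|D_0|)\leq\cN_0^+$. Since $\nu\leq\cN_0$,
\begin{equation*}
\|(1+\nu)e^{-\eps\nu}\Psi\|\lesssim\|\Psi\|+\eps^{-1}\|\one(\cN_0>2|D_0|)\Psi\|
\lesssim(1+\eps^{-1}t^{1/2})\|\Psi\|_0 .
\end{equation*}
Together with $(1-G)^2\leq\eps\cN_0$, this proves \eqref{E:c1}.

For the vector-valued function $\xi(x)=a_{x,\sigma}\Psi$ we now know that
\begin{equation}\label{E:xi}
\|\xi\|_{L^2(\Omega_0,\fm)}\lesssim\|\Psi\|_0,\qquad
\|\nabla\xi\|_{L^2(\Omega_0,\fm)}\leq t^{1/2}\|\Psi\|_0 .
\end{equation}
Thus the first bound in \eqref{E:c2} follows from \eqref{E:hardy}. The second
follows from the first, since $a_zG\Psi=g(x)Ga_z\Psi$ and
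$|\nabla g|\leq\eps|\nabla\Theta|$.

The bound on $R_\Psi$ is \eqref{E:sob}, applied for each $Y$. For the last
estimate, single out the first particle $z$ of the pair and call the remaining
configuration $Y$. The point $x$ lies in $S'$ and in one of $\nu(Y)$ balls of
radius $2\ell$. By H\"older's inequality, the expectation is
\begin{equation*}
\lesssim\int(2+\nu)\,\nu\,e^{-2\eps\nu}\,\ell^2R_\Psi(Y)^2\,dY
\lesssim\eps^{-2}\ell^2\|R_\Psi\|^2 .\qedhere
\end{equation*}
\end{proof}

\section{Dressed annihilation operators}

Fix $\sigma$, and write $b=b_{0\sigma}$ and $c=c_{0\sigma}$. The symbol $B^\#$
stands for either $B$ or $B^*$.

\begin{theorem}\label{T:dress}
We have $\|b\|\leq2$, and $b,b^*$ map $\cH^1$ into itself. For $\Psi\in\cH^1$
and every $D\supset D_0$,
\begin{equation}\label{E:dress}
\|(b^\#-c^\#)\Psi\|\lesssim\eps^{1/2}\|\Psi\|_0,\qquad
\|b^\#\Psi\|_D\lesssim\|\Psi\|_D .
\end{equation}
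The constants do not depend on $D$ or $L$.
\end{theorem}

We need a simple bound for operators of the type \eqref{E:b}.

\begin{lemma}\label{L:T}
Let $M(x,Y)$ be symmetric in $Y$ and vanish for $x\notin S$. Suppose that
$\int|M(x,Y)|^2d\fm(x)\leq w(\nu(Y))^2$ for some function $w\geq0$. Then
$(T\Psi)(Y)=\int M(x,Y)(a_{x,\sigma}\Psi)(Y)\,d\fm(x)$ satisfies
\begin{equation*}
\|T\Psi\|\leq\|\nu^{1/2}w(\nu-1)\Psi\|,\qquad
\|T^*\Phi\|\leq\|(1+\nu)^{1/2}w(\nu)\Phi\| .
\end{equation*}
\end{lemma}

\begin{proof}
Adding a particle in $S$ raises $\nu$ by one, and the number of particles in $S$
is at most $\nu$. Hence, for any function $h\geq0$,
\begin{equation}\label{E:count}
\int dY\int_Sd\fm(x)\,h(1+\nu(Y))\,|(a_{x,\sigma}\Psi)(Y)|^2\leq\la\nu h(\nu)\ra_\Psi .
\end{equation}
Apply the Cauchy--Schwarz inequality in $x$. The first claim is then
\eqref{E:count} with $h(k)=w(k-1)^2$. The second follows by duality from
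\eqref{E:count} with $h(k)=1/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:dress}]
For a real function $\varphi$ supported in $S$, let $b[\varphi]$ be the operator
\eqref{E:b} with $\varphi$ in place of $\theta$, and let
$a(\varphi)=\int\varphi\,a_{x,\sigma}\,d\fm$. Lemma \ref{L:T} gives
\begin{equation}\label{E:crude}
\|b[\varphi]^\#\Psi\|\lesssim\|\varphi\|_{L^2(\fm)}
\|(1+\nu)^{1/2}e^{-\eps\nu}\Psi\| .
\end{equation}
If $|\varphi|\leq\theta$ we can do better. Since
\begin{equation}\label{E:1-F}
(1-F(x,Y))^2\leq\sum_j\one(|x-y_j|<\ell),
\end{equation}
Lemma \ref{L:T} applies to $b[\varphi]-Ga(\varphi)$ with
$w(\nu)^2\lesssim\ell^3\nu e^{-2\eps\nu}$. This operator therefore has norm
$\lesssim\ell^{3/2}\eps^{-1}$. The anticommutation relations give
$\|a(\varphi)\|=\|\varphi\|_{L^2(\fm)}$, and
$\|\theta-\one_{Q_0}\|_{L^2(\fm)}\lesssim t^{1/2}$ by \eqref{E:theta}. We
conclude that
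\begin{equation}\label{E:sharp}
\|b[\varphi]\|\leq2\quad\text{for }|\varphi|\leq\theta,\qquad\qquad
\|b-Gc\|\lesssim\eps .
\end{equation}
Because $c$ lowers $\cN_0$ by one, $c^*\cN_0c\leq\cN_0$, and so
$\|(1-G)c\Psi\|^2\leq\eps\la\cN_0\ra_\Psi$. Also
$\|c^*(1-G)\Psi\|\leq\|(1-G)\Psi\|$. With \eqref{E:c1} and \eqref{E:sharp}, this
proves the first bound in \eqref{E:dress}.

For the second bound, let $z'=(y,\sigma')$ and $f_y(x)=f(x-y)$. We have the
pull-through formulas
\begin{align}
a_{z'}b[\varphi]&=-g(y)\,b[\varphi f_y]\,a_{z'},\label{E:pull1}\\
a_{z'}b[\varphi]^*&=-g(y)\,b[\varphi f_y]^*a_{z'}
+\delta_{\sigma\sigma'}\,\varphi(y)F(y,\cdot)G .\label{E:pull2}
\end{align}

\emph{Kinetic energy.} The weak $y$-gradient of
$g(y)\,b[\theta f_y]^\#a_{z'}\Psi$ is
\begin{equation*}
g\,b[\theta f_y]^\#\nabla_ya_{z'}\Psi+\nabla g\;b[\theta f_y]^\#a_{z'}\Psi
+g\,b[\theta\nabla_yf_y]^\#a_{z'}\Psi .
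\end{equation*}
We integrate the squared norm of each term over $y\in\Omega_D$. By
\eqref{E:sharp}, the first term gives at most $4t\cE_D(\Psi)$. By
\eqref{E:sharp} and \eqref{E:c2}, the second gives $O(t\|\Psi\|_0^2)$. The third
vanishes unless $y\in S'$, and $\|\theta\nabla_yf_y\|_{L^2(\fm)}^2\lesssim t$ by
\eqref{E:f}. By \eqref{E:crude} and \eqref{E:c1}, it gives
\begin{equation*}
\lesssim t\int_{S'}\|(1+\nu)^{1/2}e^{-\eps\nu}a_{z'}\Psi\|^2dz'
\lesssim t\|(1+\nu)e^{-\eps\nu}\Psi\|^2\lesssim t\|\Psi\|_0^2 .
\end{equation*}
For $b^*$ there is also the last term of \eqref{E:pull2}. When $y\in S$ we have
$|\nabla_yF|^2\leq\nu\sum_{y_j\in S'}|\nabla f(y-y_j)|^2$. Hence, by
\eqref{E:theta}, \eqref{E:f} and \eqref{E:c1},
\begin{equation*}
\int\big\|\nabla_y\big(\theta(y)F(y,\cdot)\big)G\Psi\big\|^2d\fm(y)
\lesssim t\|\Psi\|^2+t\|\nu G\Psi\|^2\lesssim t\|\Psi\|_0^2 .
\end{equation*}

\emph{Potential energy.} Let $z''=(y',\sigma'')$. Using \eqref{E:pull1} or
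\eqref{E:pull2} twice, and then \eqref{E:sharp}, we get
\begin{equation*}
\|a_{z''}a_{z'}b^\#\Psi\|\leq2\|a_{z''}a_{z'}\Psi\|
+f(y-y')\big(\theta(y)\|a_{z''}\Psi\|+\theta(y')\|a_{z'}\Psi\|\big).
\end{equation*}
Square this and integrate against $V(y-y')$, with $y\in\Omega_D$. Since
$\int Vf^2\lesssim t$, the result is
$\lesssim t\cE_D(\Psi)+t\la\cN_0\ra_\Psi$.

Altogether $\cE_D(b^\#\Psi)\lesssim\|\Psi\|_D^2$. The case $D=\Lambda$ shows that
$b^\#$ preserves $\cH^1$.
\end{proof}

\section{The correlation functions satisfy the Hubbard hierarchy}\label{S:hier}

If $B$ and $B^*$ are bounded on both $\cH$ and $\cH^1$, we represent $[K,B]$ by
the form
\begin{equation*}
\cC_B(\Phi,\Psi)=\cE(\Phi,B\Psi)-\cE(B^*\Phi,\Psi),\qquad\Phi,\Psi\in\cH^1 .
\end{equation*}
On the lattice side,
\begin{equation}\label{E:Hubcomm}
[c_{0\sigma},\Hub]=\sum_{i=1}^3J_i\,(2c_{0\sigma}-c_{\be_i\sigma}-c_{-\be_i\sigma})
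+U\,\mathsf{n}(0)\,c_{0\sigma},
\end{equation}
and $\mathsf{n}(0)c_{0\sigma}$ is a single monomial of degree three, since
$c_{0\sigma}^2=0$.

\begin{theorem}\label{T:comm}
For all $\Phi,\Psi\in\cH^1$,
\begin{equation*}
\big|\cC_b(\Phi,\Psi)-\la\Phi,[\Hub,c]\Psi\ra\big|
\lesssim\eps^{1/2}\|\Phi\|_0\|\Psi\|_0 .
\end{equation*}
\end{theorem}

We first draw the consequences and prove Theorem \ref{T:comm} at the end of the
section. Given a monomial $A$, let $B$ be obtained by replacing each
$c_{n\sigma}^\#$ with $b_{n\sigma}^\#$. Let $D$ be the union of the sets $n+D_0$
over the sites $n$ of $A$.

\begin{corollary}\label{C:mono}
There is $C=C(\eta,U_0)$ such that, if $A$ has degree at most $m$, then
\begin{gather*}
\|B^\#\Psi\|_D\leq\lambda^{Cm}\|\Psi\|_D,\qquad
\|(B^\#-A^\#)\Psi\|\leq\lambda^{Cm}\eps^{1/2}\|\Psi\|_D,\\
\big|\cC_B(\Phi,\Psi)-\la\Phi,[\Hub,A]\Psi\ra\big|
\leq\lambda^{Cm}\eps^{1/2}\|\Phi\|_D\|\Psi\|_D .
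\end{gather*}
\end{corollary}

\begin{proof}
The first bound is \eqref{E:dress}, iterated. For the second, write
$A=c_1\cdots c_k$ and $B=b_1\cdots b_k$, where each factor may carry a star, and
apply \eqref{E:dress} to
\begin{equation*}
B-A=\sum_jc_1\cdots c_{j-1}(b_j-c_j)b_{j+1}\cdots b_k .
\end{equation*}
For the third, note that $\cC_{b^*}(\Phi,\Psi)=-\overline{\cC_b(\Psi,\Phi)}$, so
Theorem \ref{T:comm} holds for $b^*$ too. The definition of $\cC_B$ gives
\begin{equation*}
\cC_B(\Phi,\Psi)=\sum_j\cC_{b_j}\big(b_{j-1}^*\cdots b_1^*\Phi,\;
b_{j+1}\cdots b_k\Psi\big).
\end{equation*}
By Theorem \ref{T:comm} and the first bound, we may replace $\cC_{b_j}$ by the
form of the bounded operator $[\Hub,c_j]$. By the second bound, we may then
replace the remaining $b$'s by $c$'s. The resulting sum is
$\la\Phi,[\Hub,A]\Psi\ra$.
\end{proof}

\begin{corollary}\label{C:hier}
Let $\rho$ satisfy \eqref{E:energy}, and put
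$\omega_s(A)=\tr e^{-isK}\rho\,e^{isK}A$. There is $C_1=C_1(\eta,U_0,E,T)$ such
that, for $s_0,s\in[-T,T]$ and every monomial $A$ of degree at most $m$,
\begin{equation*}
\frac1{L^3}\sum_{n\in\Lambda}\Big|\omega_s(A_n)-\omega_{s_0}(A_n)
-i\int_{s_0}^s\omega_r([\Hub,A_n])\,dr\Big|\leq\lambda^{C_1m}e^{-\eta\lambda/40}.
\end{equation*}
\end{corollary}

\begin{proof}
Let $\Psi_s=e^{-isK}\Psi$. Then
\begin{equation*}
\la B_n\ra_{\Psi_s}-\la B_n\ra_{\Psi_{s_0}}=i\int_{s_0}^s\cC_{B_n}(\Psi_r,\Psi_r)\,dr .
\end{equation*}
This is clear for $\Psi$ in the domain of $K$, and it extends to $\cH^1$ by
density, because $B_n^\#$ is bounded on $\cH^1$. By Corollary \ref{C:mono}, we
may replace $B_n$ by $A_n$ and $\cC_{B_n}$ by the form of $[\Hub,A_n]$. At each
time $r$, the cost is at most $\lambda^{Cm}\eps^{1/2}\|\Psi_r\|_{D+n}^2$. By
\eqref{E:sum} and energy conservation,
\begin{equation*}
\frac1{L^3}\sum_n\|\Psi_r\|_{D+n}^2=\|\Psi\|^2+\frac{|D|}{L^3}\,\cE(\Psi,\Psi),
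\qquad|D|\leq7^3m .
\end{equation*}
Now sum over an eigenbasis of $\rho$, and use
$\eps^{1/2}\leq2e^{-\eta\lambda/40}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:comm}]
We may assume that $\Phi$ has $N$ particles, that $\Psi$ has $N+1$, and that
$\|\Phi\|_0=\|\Psi\|_0=1$. The general case follows by the Cauchy--Schwarz
inequality, since the squared norms are additive over the sectors. We must show
that
\begin{equation}\label{E:goal}
-t\,\cC_b(\Phi,\Psi)=t\la\Phi,[c,\Hub]\Psi\ra+O(t\eps^{1/2}).
\end{equation}

Put $\Xi(x,Y)=(a_{x,\sigma}\Psi)(Y)$ and $M=\theta FG$. The vector $b^*\Phi$ is
the antisymmetrization of $\sqrt{N+1}\,M(x,Y)\Phi(Y)$, with spin $\sigma$ in the
first slot. This function has finite energy by \eqref{E:f}, and $\cE$ is
permutation invariant. We may therefore omit the antisymmetrization in
$\cE(b^*\Phi,\Psi)$. In the difference $\cE(b^*\Phi,\Psi)-\cE(\Phi,b\Psi)$, the
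terms $M\nabla_j\overline\Phi\cdot\nabla_j\Xi$ and the interactions within $Y$
cancel exactly. Only terms located near the origin remain:
\begin{equation*}
\begin{aligned}
-t\,\cC_b(\Phi,\Psi)=\iint\Big\{&\overline\Phi\Big(\nabla_xM\cdot\nabla_x\Xi
+\sum_jV(x-y_j)M\Xi\Big)\\
&+\sum_j\nabla_jM\cdot\big(\overline\Phi\,\nabla_j\Xi-\Xi\,\nabla_j\overline\Phi\big)
\Big\}\,d\fm(x)\,dY .
\end{aligned}
\end{equation*}
Let $f_j=f(x-y_j)$, $(\nabla f)_j=(\nabla f)(x-y_j)$, $V_j=V(x-y_j)$ and
$F_j=\prod_{k\neq j}f_k$. The right side equals
$\mathrm{I}+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where, with the same measure,
\begin{align*}
\mathrm{I}&=\iint FG\,\overline\Phi\;\nabla\theta\cdot\nabla_x\Xi,\\
\mathrm{II}&=\sum_j\iint\theta GF_j\,\overline\Phi\,
\big((\nabla f)_j\cdot(\nabla_x-\nabla_j)\Xi+V_jf_j\,\Xi\big),\\
\mathrm{III}&=\sum_j\iint\theta GF_j\,\Xi\;(\nabla f)_j\cdot\nabla_j\overline\Phi,\\
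\mathrm{IV}&=\sum_j\iint\theta F\,\nabla_jG\cdot
\big(\overline\Phi\,\nabla_j\Xi-\Xi\,\nabla_j\overline\Phi\big).
\end{align*}
In II and III only indices $j$ with $y_j\in S'$ contribute.

\medskip
\emph{The term} I \emph{gives the hopping.} Write $1-FG=(1-G)+G(1-F)$. By
\eqref{E:theta}, \eqref{E:1-F} and \eqref{E:c1},
\begin{equation*}
\iint(1-FG)^2|\nabla\theta|^2|\Phi|^2
\lesssim t\|(1-G)\Phi\|^2+t\ell^3\|\nu^{1/2}G\Phi\|^2\lesssim t\eps .
\end{equation*}
Since $\iint_{x\in S}|\nabla_x\Xi|^2\leq t$, replacing $FG$ by $1$ costs
$O(t\eps^{1/2})$. Then \eqref{E:hop} and \eqref{E:xi} give
\begin{equation}\label{E:I}
\mathrm{I}=t\sum_iJ_i\big\la\Phi,(2c_{0\sigma}-c_{\be_i\sigma}-c_{-\be_i\sigma})\Psi\big\ra
+O(t\eps^{1/2}).
\end{equation}

\medskip
\emph{The term} IV \emph{is negligible.} Singling out the $j$-th particle as
$z'=(y,\sigma')$, we find
\begin{equation*}
\mathrm{IV}=-\int dz'\,\nabla g(y)\cdot\Big(
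\big\la a_{z'}\Phi,b[\theta f_y]\nabla_ya_{z'}\Psi\big\ra
-\big\la\nabla_ya_{z'}\Phi,b[\theta f_y]a_{z'}\Psi\big\ra\Big).
\end{equation*}
We have $|\nabla g|\leq\eps|\nabla\Theta|$, and this is supported in $\Omega_0$.
By \eqref{E:sharp} and \eqref{E:c2},
\begin{equation}\label{E:IV}
|\mathrm{IV}|\lesssim t\eps .
\end{equation}

\medskip
\emph{The term} III \emph{is negligible.} We bound the larger quantity
\begin{equation*}
\mathcal{R}=\sum_j\iint\one_S(x)\,G\,|(\nabla f)_j|\,|\Xi|\,
\big(|\Phi|+|\nabla_j\Phi|\big).
\end{equation*}
H\"older's inequality and \eqref{E:f} give
\begin{equation*}
\int_S|(\nabla f)_j|\,|\Xi|\,d\fm(x)\lesssim\|\nabla f\|_{L^{6/5}}R_\Psi(Y)
\lesssim t\ell^{1/2}R_\Psi(Y).
\end{equation*}
There are at most $\nu$ contributing indices, and $\nu G\leq\eps^{-1}$. Hence,
by \eqref{E:c3},
\begin{equation}\label{E:III}
|\mathrm{III}|\leq\mathcal{R}\lesssim\frac{t\ell^{1/2}}{\eps}
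\int\Big(|\Phi|^2+\sum_{y_j\in S'}|\nabla_j\Phi|^2\Big)^{1/2}R_\Psi\,dY
\lesssim t\eps .
\end{equation}

\medskip
\emph{The term} II \emph{gives the on-site interaction.} We proceed in three
stages.

First we replace $F_j$ by $1$. If $x\in S$, $|x-y_j|\leq\ell$ and $F_j\neq1$,
then $y_j$ belongs to a pair counted by $\Pi(Y)$. By the Cauchy--Schwarz
inequality, the error is $\lesssim(X_1X_2)^{1/2}$, where
\begin{align*}
X_1&=\sum_j\iint\one_S(x)(1+\nu)G^2(1-F_j)^2|\Phi|^2
\big(|(\nabla f)_j|^2+V_jf_j^2\big),\\
X_2&=\iint\frac{\one_S(x)}{1+\nu}\sum_{y_j\in S'}
\big(|\nabla_x\Xi|^2+|\nabla_j\Xi|^2+V_j|\Xi|^2\big).
\end{align*}
Integrating in $x$ first and using \eqref{E:f} and \eqref{E:c3}, we get
$X_1\lesssim t\la(1+\nu)G^2\Pi\ra_\Phi\lesssim t\eps^{-2}\ell^2$. In $X_2$, the
weight $(1+\nu)^{-1}$ compensates the sum over $j$ in the first term. In the
second term it compensates the number of particles in $S$, as in
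\eqref{E:count}. Hence $X_2\lesssim t\cE_0(\Psi)\leq t$, and the error is
$O(t\ell/\eps)$.

Next we use the scattering equation. Fix $j$, write $y=y_j$, and freeze all
other variables. Put $\zeta(x,y)=u(x)^2u(y)^2\theta(x)G\,\overline\Phi$. For
almost every $y$, the function $x\mapsto\zeta\Xi$ is admissible in
\eqref{E:weak}, so
\begin{equation*}
\int\big(2(\nabla f)_j\cdot\nabla_x(\zeta\Xi)+V_jf_j\,\zeta\Xi\big)dx
=\int v(x-y)\,\zeta\Xi\,dx .
\end{equation*}
Integration by parts in $y$ at fixed $x-y$ gives
\begin{equation*}
\iint(\nabla f)_j\cdot(\nabla_x+\nabla_y)(\zeta\Xi)\,dx\,dy=0 .
\end{equation*}
We integrate the first identity in $y$ and subtract the second:
\begin{equation*}
\begin{aligned}
&\iint\zeta\big((\nabla f)_j\cdot(\nabla_x-\nabla_y)\Xi+V_jf_j\Xi\big)dx\,dy\\
&\qquad=\iint v(x-y)\,\zeta\,\Xi\,dx\,dy
-\iint\Xi\,(\nabla f)_j\cdot(\nabla_x-\nabla_y)\zeta\,dx\,dy .
\end{aligned}
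\end{equation*}
On the support of the last integrand, $y$ is in the interior of $S'$, so
$\nabla_yG=0$. By \eqref{E:theta}, we have there
\begin{equation*}
|(\nabla_x-\nabla_y)\zeta|\lesssim\one_S(x)\,u(x)^2u(y)^2\,G\,
\big(|\Phi|+|\nabla_y\Phi|\big).
\end{equation*}
After summing over $j$ and integrating the frozen variables, the last term is
thus $O(\mathcal{R})$. We have shown that
\begin{equation}\label{E:II1}
\mathrm{II}=\int\big\la d\Gamma\big(v(x-\cdot)\big)G\Phi,\;
\theta(x)\,a_{x,\sigma}\Psi\big\ra\,d\fm(x)+O(t\eps).
\end{equation}

Finally, the potential is now bounded, and the energy estimate lets us pass to
the lowest band. For $x\in S$, \eqref{E:v} and \eqref{E:c1} give
\begin{equation*}
\|d\Gamma(v(x-\cdot))G\Phi\|\lesssim t\ell^{-3}\|\nu G\Phi\|\lesssim t\ell^{-3}.
\end{equation*}
By \eqref{E:hardy} and \eqref{E:xi}, we may replace $\theta(x)a_{x,\sigma}\Psi$
by $\one_{Q_0}(x)\,c\Psi$ in \eqref{E:II1}, at the cost
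$O(t^{3/2}\ell^{-3})\leq O(t\ell^3)$. The main term becomes
\begin{equation*}
\la G\Phi,d\Gamma(\bar v)\,c\Psi\ra,\qquad
\bar v(y)=\int_{Q_0}v(x-y)\,d\fm(x).
\end{equation*}
Here $|\bar v|\lesssim t\one_{S'}$. With $P=P_{D_0}$ and
$P^\perp=\one_{\Omega_0}-P$, we have
$\bar v-P\bar vP=P^\perp\bar v+P\bar vP^\perp$. Therefore
\begin{equation*}
\big|\la G\Phi,d\Gamma(\bar v-P\bar vP)c\Psi\ra\big|
\lesssim t\Big(\la\cN_0^+\ra_{G\Phi}^{1/2}\la\cN_0\ra_{c\Psi}^{1/2}
+\la\cN_0\ra_{G\Phi}^{1/2}\la\cN_0^+\ra_{c\Psi}^{1/2}\Big)\lesssim t^{3/2}.
\end{equation*}
In the last step we used \eqref{E:en}, \eqref{E:c1}, \eqref{E:c2}, and the fact
that $c$ commutes with $\cN_0^+$. It remains to compute
\begin{equation*}
d\Gamma(P\bar vP)=\sum_{n\in D_0}v_n\,\mathsf{n}(n),\qquad
v_n=\int_{Q_n}\int_{Q_0}v(x-y)\,u(x)^2u(y)^2\,dx\,dy .
\end{equation*}
We know that $\int v=8\pi\fa$, $\int|v|\lesssim t$ and $|\nabla u^2|\lesssim1$.
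The points of $Q_0$ within $\ell$ of its boundary form a set of volume
$O(\ell)$. Consequently
\begin{equation*}
v_n=\delta_{n0}\,8\pi\fa\int_{Q_0}u^4\,dx+O(t\ell)=\delta_{n0}\,tU+O(t\ell).
\end{equation*}
The operator $\mathsf{n}(0)c$ is bounded, so \eqref{E:c1} allows us to replace
$G\Phi$ by $\Phi$. This yields
\begin{equation}\label{E:II}
\mathrm{II}=tU\la\Phi,\mathsf{n}(0)\,c\Psi\ra+O(t\eps^{1/2}).
\end{equation}
Adding \eqref{E:I}, \eqref{E:IV}, \eqref{E:III} and \eqref{E:II}, and comparing
with \eqref{E:Hubcomm}, we obtain \eqref{E:goal}.
\end{proof}

\section{Uniqueness for the Hubbard hierarchy}

The argument of this section is a quantitative form of Robinson's estimate on
iterated commutators \cite{Robinson}.

\begin{proof}[Proof of Theorem \ref{T:dyn}]
We treat $s\geq0$; negative times are handled in the same way. Let
$\omega_s^{\mathrm{Hub}}(A)=\tr e^{-is\Hub}\rho\,e^{is\Hub}A$, and put
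\begin{equation*}
\Delta_s(m)=\max_{\deg A\leq m}\frac1{L^3}\sum_{n\in\Lambda}
\big|\omega_s(A_n)-\omega_s^{\mathrm{Hub}}(A_n)\big| .
\end{equation*}
Then $\Delta_0(m)=0$ and $\Delta_s(m)\leq2$. By \eqref{E:Hubcomm} and the Leibniz
rule, $[\Hub,A]$ is a combination of monomials of degree at most $m+2$. The
absolute values of the coefficients add up to at most $C_0m$, where
$C_0=12+U_0$. The state $\omega_s^{\mathrm{Hub}}$ solves the hierarchy exactly.
Hence Corollary \ref{C:hier} gives, for $0\leq s_0\leq s\leq T$,
\begin{equation}\label{E:iter}
\Delta_s(m)\leq\Delta_{s_0}(m)+\lambda^{C_1m}e^{-\eta\lambda/40}
+C_0m\int_{s_0}^s\Delta_r(m+2)\,dr .
\end{equation}
Let $M_0=\eta\lambda/(80C_1\log\lambda)$. For $m\leq M_0$ and large $\lambda$,
the middle term is at most $e^{-M_0}$. Let $s_*=(4e^2C_0)^{-1}$.

Suppose that $10\leq M\leq M_0$ and that $\Delta_{s_0}(m)\leq e^{-M}$ for all
$m\leq M$. We claim that
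\begin{equation}\label{E:claim}
\Delta_s(m)\leq e^{-M/10}\qquad\text{for }m\leq M/10,\quad
s_0\leq s\leq\min(s_0+s_*,T).
\end{equation}
To see this, iterate \eqref{E:iter} $k=\lfloor M/4\rfloor$ times. The degree
stays below $M$, and we get
\begin{equation*}
\Delta_s(m)\leq2e^{-M}\sum_{j<k}\gamma_j+2\gamma_k,\qquad
\gamma_j=\frac{(C_0s_*)^j}{j!}\,m(m+2)\cdots(m+2j-2).
\end{equation*}
Since $\gamma_j\leq(2C_0s_*)^j\binom{m+j-1}{j}\leq2^me^{-2j}$, it follows that
\begin{equation*}
\Delta_s(m)\leq2^{M/10}\big(3e^{-M}+2e^2e^{-M/2}\big)\leq e^{-M/10}.
\end{equation*}
This proves \eqref{E:claim}. We start from $s_0=0$ and $M=M_0$, and apply
\eqref{E:claim} $q=\lceil T/s_*\rceil$ times. For large $\lambda$ we obtain
$\Delta_s(m)\leq\exp(-10^{-q}M_0)$ for all $s\leq T$ and $m\leq10^{-q}M_0$. None
of the constants depends on $L$ or $\rho$.
\end{proof}

\section{Limit points of the Gibbs states}

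For the Hubbard model on $\mathbb{Z}^3$, put $\delta(A)=i[\Hub-\mu\cN,A]$ for
polynomials $A$ in the $c_{n\sigma}^\#$. The closure of $\delta$ generates the
dynamics of the CAR algebra. We use two known results.

\begin{theorem}[Roepstorff, Araki, Sewell; {\cite[Theorem 5.3.15]{BR}}]\label{T:EEB}
A state $\omega$ is a KMS state at $\beta\in(0,\infty)$ if and only if
\begin{equation}\label{E:EEB}
-i\beta\,\omega(A^*\delta(A))\geq\omega(A^*A)\log\frac{\omega(A^*A)}{\omega(AA^*)}
\end{equation}
for all $A$ in the domain of the generator.
\end{theorem}

The function $x\log(x/y)$ is lower semicontinuous on $[0,\infty)^2$, so it is
enough to check \eqref{E:EEB} for polynomials. A ground state is by definition a
state with $-i\omega(A^*\delta(A))\geq0$.

\begin{theorem}[Araki and Moriya \cite{AM}]\label{T:AM}
For an even, translation invariant, finite range interaction of lattice
fermions, every translation invariant KMS state attains the supremum in the
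Gibbs variational principle for the pressure.
\end{theorem}

Using such a state $\omega$ as a trial state at other chemical potentials, we see
that $\omega(\mathsf{n}(0))$ is a subgradient of
$p^{\mathrm{Hub}}(\beta,\cdot)$ at $\mu$.

\begin{lemma}\label{L:Gibbs}
Let $\beta<\infty$. For $\lambda$ large, depending on $\beta$, and for all $L$
and $\mu$,
\begin{equation}\label{E:Z}
0\leq\log Z(\beta,\mu)\leq3e^{\beta\mu}L^3 .
\end{equation}
For each $\beta\in(0,\infty]$ and $\mu$, the states $\rho_{\beta,\mu}$ satisfy
\eqref{E:energy} with $E$ independent of $L$ and of large $\lambda$.
\end{lemma}

\begin{proof}
The vacuum gives $Z\geq1$. For the upper bound we use the min-max principle. Drop
$V$ and decouple the cells by Neumann conditions. Let
$0=\epsilon_0\leq\epsilon_1\leq\cdots$ be the eigenvalues of the form
$t^{-1}\int_{Q_0}|\nabla\xi|^2d\fm$ on $L^2(Q_0,\fm)$. By \eqref{E:poin},
$t\epsilon_1\geq1$. By \eqref{E:theta},
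\begin{equation*}
\int_{Q_0}|\nabla(u\xi)|^2dx\lesssim\int_{Q_0}\big(|\nabla\xi|^2+|\xi|^2\big)d\fm .
\end{equation*}
Comparison with the Neumann Laplacian of the unit cube then gives
$k^{2/3}\lesssim t\epsilon_k+1\leq2t\epsilon_k$ for $k\geq1$. Hence
$\sum_{k\geq1}e^{-\beta\epsilon_k}\to0$ as $\lambda\to\infty$, and
\begin{equation*}
\log Z\leq2L^3\sum_{k\geq0}\log\big(1+e^{\beta\mu}e^{-\beta\epsilon_k}\big)
\leq3e^{\beta\mu}L^3 .
\end{equation*}
Since $\log Z$ is convex in the coefficient of $K$,
\begin{equation*}
\tfrac\beta2\tr\rho_{\beta,\mu}K\leq\log Z(\beta/2,2\mu)-\log Z(\beta,\mu)
\leq3e^{\beta\mu}L^3 .
\end{equation*}
For $\beta=\infty$, comparison with the vacuum and \eqref{E:en} give
$\tr\rho K\leq|\mu|\tr\rho\cN\leq|\mu|(2L^3+t\tr\rho K)$, which suffices once
$|\mu|t\leq\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:eq}]
(i) Let $\omega$ be a limit point, and pass to a subsequence converging to it.
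The states $\rho=\rho_{\beta,\mu}$ are translation invariant, and hence so is
$\omega$. Write $\rho=\sum_ip_i|\Psi_i\ra\la\Psi_i|$, where the $\Psi_i$ form an
orthonormal basis of $\cH$ with $(K-\mu\cN)\Psi_i=E_i\Psi_i$. By translation
invariance, \eqref{E:sum} and Lemma \ref{L:Gibbs},
$\sum_ip_i\|\Psi_i\|_D^2\leq1+E|D|$ for every $D$.

Fix a polynomial $A$, write it as a combination of monomials, and let $B$ be the
same combination of the dressed monomials. The operators $B^\#$ preserve $\cH$
and $\cH^1$. Put $B_{ji}=\la\Psi_j,B\Psi_i\ra$. Then
\begin{equation*}
\mathcal{X}:=\sum_ip_i\Big(\cC_B(B\Psi_i,\Psi_i)-\mu\la B\Psi_i,[\cN,B]\Psi_i\ra\Big)
=\sum_{i,j}p_i(E_j-E_i)|B_{ji}|^2 .
\end{equation*}
The sums converge absolutely because $B$ is bounded on $\cH^1$ and
$\tr\rho K<\infty$. Since $b_{n\sigma}$ lowers $\cN$ by one, $[\cN,B]$ is the
dressed version of $[\cN,A]$. Corollary \ref{C:mono} and the convergence of the
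parameters now give
\begin{equation*}
\mathcal{X}\to-i\omega(A^*\delta(A)),\qquad\tr\rho B^*B\to\omega(A^*A),\qquad
\tr\rho BB^*\to\omega(AA^*).
\end{equation*}
If $\beta=\infty$, then $\mathcal{X}\geq0$, and $\omega$ is a ground state. If
$\beta<\infty$, then $\beta(E_j-E_i)=\log(p_i/p_j)$, and Jensen's inequality
gives
\begin{equation*}
\beta\mathcal{X}\geq\tr\rho B^*B\;\log\frac{\tr\rho B^*B}{\tr\rho BB^*}.
\end{equation*}
By lower semicontinuity, \eqref{E:EEB} holds for $\omega$, and Theorem
\ref{T:EEB} applies.

(ii) Let $\beta<\infty$. By \eqref{E:en} and Lemma \ref{L:Gibbs},
\begin{equation*}
\partial_\mu p_{\lambda,L}(\beta,\mu)=L^{-3}\tr\rho_{\beta,\mu}\cN
=\tr\rho_{\beta,\mu}\mathsf{n}(0)+o(1).
\end{equation*}
By weak* compactness, part (i) and Theorem \ref{T:AM}, this converges to
$\partial_\mu p^{\mathrm{Hub}}(\beta,\mu)$ whenever that derivative exists, hence
for almost every $\mu$. The left side is nonnegative and increasing in $\mu$, so
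dominated convergence gives
\begin{equation*}
p_{\lambda,L}(\beta,\mu)-p_{\lambda,L}(\beta,\mu_0)\to
p^{\mathrm{Hub}}(\beta,\mu)-p^{\mathrm{Hub}}(\beta,\mu_0).
\end{equation*}
At $\mu_0$ both pressures lie in $[0,3e^{\beta\mu_0}/\beta]$, by \eqref{E:Z} and
because $\Hub\geq0$. Letting $\mu_0\to-\infty$ proves the claim for
$\beta<\infty$.

Finally, let $E_0\leq0$ be the ground state energy of $K-\mu\cN$. For
$\beta\geq1$ we have $e^{-\beta E_0}\leq Z(\beta,\mu)\leq e^{-(\beta-1)E_0}Z(1,\mu)$.
Thus
\begin{equation*}
0\leq p_{\lambda,L}(\beta,\mu)-p_{\lambda,L}(\infty,\mu)
\leq\beta^{-1}p_{\lambda,L}(1,\mu)\leq3e^\mu/\beta .
\end{equation*}
The same bound holds for the Hubbard model, and the case $\beta=\infty$ follows.
\end{proof}

\section{Conclusion}

We have derived the dynamics and the equilibrium theory of the repulsive Hubbard
model from the 3D many-body Schr\"odinger operator, uniformly in the size of the
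system, and we have confirmed the coupling constant $8\pi\fa\int u^4$. A bound on
the mean energy per site is enough to remove every divergence from the
hierarchy \eqref{E:BBGKY}. The proof uses the Pauli principle and the sign of $V$
in an essential way. It does not cover the Bose--Hubbard model, attractive
interactions, or the Coulomb interaction of electrons in a solid.

\appendix

\section{Basic facts on the lattice and the scattering solution}\label{A:basic}

In the first lemma we work in one dimension and drop the index $i$. We write
$I=[-\frac12,\frac12]$ and $d\fm=u^2dx$, and we define
\begin{equation*}
\theta(x)=t\int_{|x|}^1u^{-2}\quad\text{for }|x|\leq1,\qquad
\theta(x)=0\quad\text{otherwise}.
\end{equation*}
The functions $\xi$ below are locally $H^1$ and may take values in a Hilbert
space.

\begin{lemma}\label{L:1D}
For large $\lambda$, the following hold with an absolute constant $C$.

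\textnormal{(i)} $|u'|\leq\lambda u$, $u^2\leq2\lambda$, $tu^{-2}\leq2\lambda$ and
$e^{-\lambda}\leq t\leq e^{-\lambda/5}$.

\textnormal{(ii)} $\int_I|\xi-\xi(0)|^2d\fm\leq\int_I|\xi'|^2d\fm$.

\textnormal{(iii)} $\theta(x)+\theta(x-1)=1$ on $[0,1]$,
$\int|\theta-\one_I|^2d\fm\leq t$, and
\begin{equation*}
\int\theta'\xi'\,d\fm=t\big(2\xi(0)-\xi(1)-\xi(-1)\big).
\end{equation*}

\textnormal{(iv)} $\int|\theta'|^2|\xi|^2d\fm\leq C\int_{-1}^1(t|\xi|^2+|\xi'|^2)d\fm$.

\textnormal{(v)} The lowest band is $\fe+2t(1-\cos k)(1+r(k))$, with
$|r(k)|\leq Ct^{1/2}$.
\end{lemma}

\begin{proof}
The function $u$ is even and periodic, so $u'(0)=u'(\frac12)=0$. On
$[0,\frac12]$, $u''=(\lambda^2\sin^2\pi x-\fe)u$ changes sign once, from negative
to positive. Hence $u$ decreases there.

(i) On $[0,\frac12]$, the function $p=-u'/u\geq0$ vanishes at the endpoints and
solves $p'=p^2-\lambda^2\sin^2\pi x+\fe$. At its maximum, $p^2\leq\lambda^2$.
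Thus $u(x)\geq u(0)e^{-\lambda|x|}$ and
$u(x)\leq u(\frac12)e^{\lambda|x-1/2|}$. Integrating these gives
$u(0)^2\leq2\lambda$ and $t\leq2\lambda u(\frac12)^2$. Since $u(0)\geq1$, we also
get $t\geq e^{-\lambda}$. A trial function of width $\lambda^{-1/2}$ shows that
$\fe\leq C\lambda$, so $u''\geq\lambda^2u/4$ on $[\frac14,\frac12]$. Therefore
$u(\frac14)\geq u(\frac12)\cosh(\lambda/8)$, and
$t\leq16\lambda^2e^{-\lambda/4}$.

(ii) Since $u$ decreases in $|x|$ on $I$, we have
$u(x)^2|\xi(x)-\xi(0)|^2\leq|x|\int_I|\xi'|^2u^2$ for $x\in I$. Integrate in $x$.

(iii) The first identity follows from $u(1-x)=u(x)$, and the last from
$u^2\theta'=-t\operatorname{sgn}x$ on $(-1,1)$. On $I$ we have
$0\leq1-\theta\leq\min(1,t|x|u^{-2})$, so $\int_I(1-\theta)^2d\fm\leq t/4$. By
the first identity, the complement of $I$ contributes the same amount.

(iv) We have $\int|\theta'|^2d\fm=2t$. For $|x|\leq1$,
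\begin{equation*}
|\xi(x)|\leq|\xi(0)|+t^{-1/2}\Big(\int_{-1}^1|\xi'|^2d\fm\Big)^{1/2},
\end{equation*}
and (ii) controls $|\xi(0)|$.

(v) If $\xi(x+1)=e^{ik}\xi(x)$, the Cauchy--Schwarz inequality gives
\begin{equation*}
\int_0^1|\xi'|^2d\fm\geq t|\xi(1)-\xi(0)|^2=2t(1-\cos k)|\xi(0)|^2,
\end{equation*}
with equality for $\xi=\sum_ne^{ikn}\theta(\cdot-n)$. By (ii), a normalized $\xi$
with energy at most $Ct$ has $\big||\xi(0)|-1\big|\leq C't^{1/2}$. This applies
to the normalized trial function and hence to the minimizer.
\end{proof}

We return to three dimensions. With $\theta_i$ the function above for the depth
$\lambda_i$, set
\begin{equation*}
\theta(x)=\prod_{i=1}^3\theta_i(x^i),\qquad
\Theta(x)=\prod_{i=1}^3\sum_{|k|\leq2}\theta_i(x^i-k).
\end{equation*}
Then $\Theta=1$ on $S'$ and $\Theta=0$ outside $[-3,3]^3$. Lemma \ref{L:1D} gives
\begin{equation}\label{E:theta}
u+|\nabla\log u|+|\nabla\theta|\lesssim1,\qquad
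u^2|\nabla\theta|^2\lesssim t\one_S,\qquad
\|\theta-\one_{Q_0}\|_{L^2(\fm)}\lesssim t^{1/2}.
\end{equation}

\begin{lemma}\label{L:3D}
Let $\bar\xi_n=\int_{Q_n}\xi\,d\fm$, and let $\|\cdot\|$ denote the norm of
$L^2(\Omega_0,\fm)$. Then
\begin{gather}
\int_{Q_n}|\xi-\bar\xi_n|^2d\fm\leq\int_{Q_n}|\nabla\xi|^2d\fm,\label{E:poin}\\
\Big|\int\nabla\theta\cdot\nabla\xi\,d\fm
-\sum_it_i(2\bar\xi_0-\bar\xi_{\be_i}-\bar\xi_{-\be_i})\Big|
\lesssim t\big(\|\nabla\xi\|+t^{1/2}\|\xi\|\big),\label{E:hop}\\
\big\||\nabla\Theta|\,\xi\big\|+\|\theta\xi-\one_{Q_0}\bar\xi_0\|
\lesssim\|\nabla\xi\|+t^{1/2}\|\xi\|,\label{E:hardy}\\
\|u\xi\|_{L^6(S',dx)}\lesssim\|\nabla\xi\|+\|\xi\|.\label{E:sob}
\end{gather}
\end{lemma}

\begin{proof}
Inequality \eqref{E:poin} follows from Lemma \ref{L:1D}(ii), because the variance
for a product probability measure is at most the sum of the averaged
one-variable variances.

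For \eqref{E:hop}, consider $i=1$ and write $x=(x^1,x')$. By Lemma
\ref{L:1D}(iii),
\begin{equation*}
\int\partial_1\theta\,\partial_1\xi\,d\fm
=t_1\int\theta_2\theta_3\,\big(2\xi(0,x')-\xi(1,x')-\xi(-1,x')\big)\,u_2^2u_3^2\,dx' .
\end{equation*}
Replace each $\xi(k,x')$ by the $u_1^2$-average of $\xi(\cdot,x')$ over $k+I$. By
Lemma \ref{L:1D}(ii), the error is $\lesssim t\|\nabla\xi\|$. Then replace
$\theta_2\theta_3$ by $\one_{I\times I}$. By Lemma \ref{L:1D}(iii), the error is
$\lesssim t^{3/2}\|\xi\|$.

The first term in \eqref{E:hardy} is bounded by Lemma \ref{L:1D}(iv), applied in
each variable. For the second, let $\bar\xi=\sum_{n\in D_0}\bar\xi_n\one_{Q_n}$,
and write
\begin{equation*}
\theta\xi-\one_{Q_0}\bar\xi_0=\theta(\xi-\bar\xi)+(\theta-\one_{Q_0})\bar\xi .
\end{equation*}
Now use \eqref{E:poin}, \eqref{E:theta} and $|\bar\xi_n|\leq\|\xi\|$. Finally,
\eqref{E:sob} is the Sobolev inequality on the cube $S'$, combined with
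$|\nabla u|\lesssim u$.
\end{proof}

We recall the standard facts on the scattering length; see
\cite[Appendix C]{LSSY}. It is defined by
\begin{equation*}
8\pi\fa=\min\Big\{\int2|\nabla\phi|^2+V|\phi|^2\;:\;
1-\phi\in\dot H^1(\mathbb{R}^3)\Big\}.
\end{equation*}
The minimizer $f_0$ is radial and subharmonic, with $0\leq f_0\leq1$, and it
equals $1-\fa/|x|$ outside the range of $V$. Hence $r^2f_0'(r)$ increases to
$\fa$, and $|\nabla f_0|\leq\fa|x|^{-2}$. Call $h$ \emph{admissible} if $h\in H^1$
has compact support and $\int V|h|^2<\infty$. The Euler--Lagrange equation states
that $\int2\nabla f_0\cdot\nabla h+Vf_0h=0$ for admissible $h$.

Fix a smooth radial function $0\leq\chi\leq1$, with $\chi=1$ for $|x|\leq\frac12$
and $\chi=0$ for $|x|\geq1$. Define
\begin{equation*}
f=1-\chi(x/\ell)(1-f_0),\qquad
v=-2\triangle\Big(\big(1-\chi(x/\ell)\big)\frac{\fa}{|x|}\Big).
\end{equation*}

\begin{lemma}
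We have $0\leq f\leq1$, and $f=1$ for $|x|\geq\ell$. Moreover
\begin{gather}
\int|\nabla f|^2+Vf^2\lesssim t,\qquad\|\nabla f\|_{L^{6/5}}\lesssim t\ell^{1/2},
\label{E:f}\\
|v|\lesssim t\ell^{-3}\one(|x|\leq\ell),\qquad\int v=8\pi\fa,\label{E:v}\\
\int2\nabla f\cdot\nabla h+Vfh=\int vh\qquad\text{for admissible }h.\label{E:weak}
\end{gather}
\end{lemma}

\begin{proof}
The range of $V$ is at most $\ell/4$. Hence $f-f_0=(1-\chi(x/\ell))\fa/|x|$ is
smooth and vanishes on the support of $V$, and \eqref{E:weak} follows. Since
$1/|x|$ is harmonic away from the origin, $v$ is supported in
$\ell/2\leq|x|\leq\ell$. Scaling and the divergence theorem give \eqref{E:v}.
Finally, $f=f_0$ for $|x|\leq\ell/2$, and
$|\nabla f|\leq C\fa|x|^{-2}\one(|x|\leq\ell)$ everywhere. This gives
\eqref{E:f}, because $\fa\lesssim t$.
\end{proof}

\section{Deducing Proposition \ref{P:data} from Corollary \ref{C:mono}}

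Fix a large integer $R$. If $L\leq R^2$, we regard $\Lambda$ as a single block.
Otherwise we choose as blocks cubes of $R^3$ sites, at mutual distance at least
$4$ in the maximum norm, which cover all but $CL^3/R$ sites.

The restriction of $\omega$ to a block $\Sigma$ is even. It is therefore a convex
combination of states given by unit vectors $A\vac$, where $\vac$ is the vacuum
and $A$ is a polynomial of definite parity in the $c_{n\sigma}^*$, $n\in\Sigma$.
The degree and the coefficients of $A$ are bounded in terms of $R$. Let $B$ be
the dressed version of $A$. Since $\|\vac\|_D=1$ and $K\vac=\Hub\vac=0$,
Corollary \ref{C:mono} gives $\|(B-A)\vac\|=o(1)$ and
\begin{equation*}
\cE(B\vac,B\vac)=\cC_B(B\vac,\vac)=\la A\vac,\Hub A\vac\ra+o(1)
\leq(24+U_0)|\Sigma|+o(1).
\end{equation*}
For fixed $R$, these limits as $\lambda\to\infty$ are uniform in $L$, $\Sigma$
and $A$. Let $\rho_\Sigma$ be the same convex combination of the normalized
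vectors $B\vac$.

All particles of $\rho_\Sigma$ lie within distance $1$ of $\Sigma$ in the maximum
norm. Different blocks thus occupy disjoint regions and do not interact. Let
$\rho$ be the antisymmetrized product of the even states $\rho_\Sigma$. Its energy
is the sum of theirs, which is at most $(25+U_0)L^3$ for large $\lambda$. On the
algebra of each block, $\rho$ agrees with $\omega$ up to $o(1)$. For a fixed
monomial $A$, all but a fraction $C_A/R$ of the translates $A_n$ lie inside a
block. Hence
\begin{equation*}
\limsup_{\lambda\to\infty}\frac1{L^3}\sum_n|\tr\rho A_n-\omega(A_n)|\leq\frac{2C_A}R .
\end{equation*}
Letting $R$ tend to infinity slowly enough with $\lambda$ completes the proof.
\qed

\end{document}
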